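\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\St}{St}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HC}{\mathcal H}
\newcommand{\EC}{\mathcal E}
\newcommand{\OC}{\mathcal O}

\title{Smooth representations of tree groups in arbitrary characteristic}
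\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible smooth representations of the automorphism group of a regular tree over an algebraically closed field of any characteristic, and we show that they are admissible. This extends Olshanskii's theorem on complex representations. The proof uses no Haar measure and applies to all groups with an independence property in the sense of Tits. For Burger--Mozes groups it gives a numerical criterion for admissibility. We also show that every irreducible smooth mod $p$ representation of $\GL_2(\Q_p)/p^{\Z}$, the supersingular ones included, extends uniquely to a non-linear group that depends only on the residue field.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be the regular tree of valency $d\ge 3$ and let $k$ be an algebraically closed field of characteristic $p\ge0$. We consider the problem of listing the irreducible smooth $k$-representations of $\Aut(X)$ and of its large closed subgroups. Over $\C$, spherical functions were studied by Cartier \cite{Car}, and the problem for $\Aut(X)$ was solved by Olshanskii \cite{Ols} (see also \cite{FTN}). An irreducible representation is spherical, special or cuspidal, and it is always admissible. Amann \cite{Ama} carried the unitary form of this trichotomy over to groups with the independence property of Tits \cite{Tit}, and Semal \cite{Sem} extended its cuspidal part to a wider class. The corresponding type I problem for Burger--Mozes groups is settled in \cite{Ama,Cio,HR}.

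These proofs average over compact open subgroups. This is impossible when $0<p<d$, because $p$ then divides the pro-order of every compact open subgroup of $\Aut(X)$. To our knowledge no classification was available in this range, even for $d=3$ and $p=2$.

For linear groups acting on trees, the loss of averaging is serious. The mod $p$ representations of $\GL_2(\Q_p)$ were classified by Barthel--Livn\'e \cite{BL} and Breuil \cite{Bre}. Over larger $p$-adic fields the classification is open, and the supersingular representations are not even finitely presented \cite{Sch,Wu}. In particular the resolutions of Schneider--Stuhler \cite{SS} break down.

We shall see that for the groups below these resolutions survive in every characteristic.

\begin{itemize}
\item The group $\Aut(X)$, and the group $U(F)$ of Burger--Mozes \cite{BM}, which consists of the automorphisms whose local actions lie in a given group $F\subset\mathfrak S_d$.
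\item More generally, the $n$-closed groups of Banks--Elder--Willis \cite{BEW}, in which membership can be tested on balls of radius $n$.
\item A non-linear, locally pro-$p$ group $\hat G_q$ attached to a finite field $\F_q$ of characteristic $p$. It is the automorphism group of a tree of planes over $\F_q$ (see \S\ref{ssex}). It receives a homomorphism from $\GL_2(K)/\varpi^{\Z}$ for every local field $K$ with residue field $\F_q$ and uniformizer $\varpi$.
\end{itemize}

We first state the result for $G=\Aut(X)$. Let $\varepsilon(g)=(-1)^{\mathrm{dist}(v,gv)}$, where $v$ is any vertex. Let $\mathsf A$ be the adjacency operator on the space $k[X]$ of finitely supported functions on the vertices. The cuspidal pairs $(S,\sigma)$ are defined in \ref{defcusp}. They consist of a finite subtree $S$ and a representation $\sigma$ of a finite quotient of its stabilizer $G_S$.

\begin{thmintro}\label{thmA}
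In every characteristic, the irreducible smooth $k$-representations of $G=\Aut(X)$ are admissible. They form the following four disjoint families.
\begin{enumerate}
\item The characters $1$ and $\varepsilon$.
\item If $d\neq0$ in $k$, the special representations $\St=C^\infty(\partial X,k)/k$ and $\St\otimes\varepsilon$.
\item The representations $\pi_a=k[X]/(\mathsf A-a)k[X]$, for $a\in k\setminus\{d,-d\}$.
\item The cuspidal representations $\cind_{G_S}^G\sigma$, for $(S,\sigma)$ a cuspidal pair taken up to conjugacy.
\end{enumerate}
There are no isomorphisms between these representations, except that $\varepsilon=1$ when $p=2$.
\end{thmintro}

The proof has a part that is common to all our examples. Each of them has a family of compact open subgroups $U_v$, indexed by the vertices, which we call an \emph{independent level structure}. A smooth representation $\pi$ gives spaces $\pi^{U_v}$, glued along the edges. Following Pa\v sk\=unas \cite{Pas}, we call such data a \emph{diagram}, and we write $H_0(D)$ for the representation obtained by gluing a diagram $D$.

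\begin{thmintro}\label{thmB}
Let $G$ have an independent level structure and let $k$ be any field. The functor $H_0$ is an equivalence from diagrams to smooth representations generated by their $U_v$-invariants. Every irreducible smooth representation is of exactly one of the following two kinds, and all representations of these kinds are irreducible.
\begin{enumerate}
\item $H_0(D)$, for a simple diagram $D$, unique up to isomorphism. It is admissible if and only if all the spaces $D_v$ are finite-dimensional.
\item $\cind_{G_S}^G\sigma$, for a cuspidal pair with $|S|\ge2$, unique up to conjugacy. It is always admissible.
\end{enumerate}
\end{thmintro}

Like Olshanskii, we work at an extremal vertex of a finite subtree, with the subgroup supported beyond that vertex. Instead of averaging over this subgroup, we apply an operator $a-1$ with $a$ in it. This operator kills the contributions of all the other vertices, in any characteristic.

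Now let $F\subset\mathfrak S_d$ be transitive, with point stabilizer $H$. A diagram for $U(F)$ is a $kF$-module $V$ with an involution of $V^H$, so the first kind of representation is governed by the finite group $F$. Put
\[
r_k(F)=\sum_L\dim L^H,
\]
where $L$ runs over the composition factors of $k[F/H]$, with multiplicity. We always have $r_k(F)\ge2$. In characteristic $0$, this number is the rank of the permutation group $F$.

\begin{thmintro}\label{thmC}
Let $F\subset\mathfrak S_d$ be transitive.
\begin{enumerate}
\item If $r_k(F)=2$, then all irreducible smooth $k$-representations of $U(F)$ are admissible. The non-cuspidal ones are in bijection with the simple modules of $k\langle s,t\rangle/(s^2-1,\,t^2-dt)$.
\item If $r_k(F)>2$ and $d\ne0$ in $k$, then $U(F)$ has an irreducible smooth $k$-representation that is not admissible.
\end{enumerate}
\end{thmintro}

Theorem \ref{thmA} will follow from the equality $r_k(\mathfrak S_d)=2$. Our last statement concerns the third example. Its diagrams are the basic diagrams of Breuil--Pa\v sk\=unas \cite{BP} on which $\varpi$ and the first congruence subgroup act trivially.

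\begin{thmintro}\label{thmD}
Let $k=\bar\F_p$ and let $q$ be a power of $p$.
\begin{enumerate}
\item The irreducible smooth representations of $\hat G_q$ are in bijection with the simple diagrams. The admissible ones correspond to the finite-dimensional diagrams.
\item Restriction is a bijection from the isomorphism classes of irreducible smooth representations of $\hat G_p$ to those of $\GL_2(\Q_p)/p^{\Z}$. In particular, all irreducible smooth representations of $\hat G_p$ are admissible.
\end{enumerate}
\end{thmintro}

\begin{rem*}\leavevmode
\begin{itemize}
\item Theorem \ref{thmC} leaves one case undecided, namely $r_k(F)>2$ with $p\mid d$.
\item For $q>p$ we do not list the simple diagrams of Theorem \ref{thmD}. Infinite-dimensional ones are constructed, for $p>3$, by Ghate--Le--Sheth \cite{GLS}.
\item Let $K\neq\Q_p$ be a finite extension of $\Q_p$. No irreducible admissible supersingular representation of $\GL_2(K)/\varpi^\Z$ extends smoothly to $\hat G_q$. Indeed, by Theorem \ref{thmD} it would be finitely presented, which is excluded by \cite{Sch,Wu}.
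\item The second part of Theorem \ref{thmD} uses a theorem of Ollivier \cite{Oll}, recalled in \ref{thmOll}. The other proofs are self-contained.
\end{itemize}
\end{rem*}

\subsection*{Notation}

In Sections \ref{secconv} and \ref{secdiag}, the field $k$ is arbitrary and $X$ is any locally finite tree. We identify a tree with its set of vertices. Subtrees are non-empty.

A representation is \emph{smooth} if all its vectors have open stabilizers. It is \emph{admissible} if, in addition, the invariants of each compact open subgroup are finite-dimensional. For an open subgroup $J\subset G$ we put $\cind_J^G\sigma=kG\otimes_{kJ}\sigma$. An \emph{involution} of a vector space is a linear map whose square is the identity.

\section{Conventions on groups acting on trees}\label{secconv}

\subsection{Half-trees}

For an oriented edge $e=(v,w)$, let $X_e$ be the set of vertices that are closer to $w$ than to $v$. We say that $e$ is \emph{terminal} for a finite set of vertices $S$ if $S\cap X_e=\{w\}$. If $S$ is a subtree with at least two vertices, this means that $w$ is a leaf of $S$ and that $v$ is its neighbour in $S$. If $S=\{w\}$, every edge pointing to $w$ is terminal.

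\begin{lem}\label{lemleaf}
Let $R$ be a subtree and $S$ a finite set of vertices not contained in $R$. There is an edge $e$, terminal for $S$, such that $R\cap X_e=\emptyset$.
\end{lem}

\begin{proof}
Choose $w\in S$ as far from $R$ as possible. Let $v$ be its neighbour in the direction of $R$, and put $e=(v,w)$. Then $X_e$ misses $R$, and the vertices of $X_e\setminus\{w\}$ are farther from $R$ than $w$ is.
\end{proof}

\subsection{Independent level structures}

Let $G$ be a locally profinite group acting on $X$ with compact open vertex stabilizers $G_v$. The action need not be faithful and may invert edges.

\begin{defi}\label{deflevel}
An \emph{independent level structure} is a family of open subgroups $U_v\subset G_v$, for $v\in X$, with the following properties.
\begin{enumerate}
\item[(L1)] We have $gU_vg^{-1}=U_{gv}$ for all $g\in G$, the group $U_v$ fixes the neighbours of $v$, and $\bigcap_vU_v=1$.
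\item[(L2)] For every oriented edge $e=(v,w)$, we have $U_v\subset A_eU_w$, where $A_e=\bigcap_{x\notin X_e}U_x$.
\end{enumerate}
\end{defi}

By (L1), the group $A_e$ fixes $w$ and all the vertices outside $X_e$. Hence it fixes pointwise every set for which $e$ is terminal.

For a finite subtree $S$, let $G_S$ be its setwise stabilizer and let $U_S=\bigcap_{x\in S}U_x$. The group $U_S$ is normal of finite index in $G_S$. By compactness, the groups $U_S$ form a basis of neighbourhoods of $1$.

\begin{lem}\label{lemfact}
Let $S$ be a finite subtree with $|S|\ge2$ and let $e=(v,w)$ be terminal for $S$. Then $U_{S\setminus\{w\}}=A_eU_S$.
\end{lem}

\begin{proof}
Both $A_e$ and $U_S$ lie in $U_{S\setminus\{w\}}$. Conversely, an element $u\in U_{S\setminus\{w\}}\subset U_v$ can be written $au'$ with $a\in A_e$ and $u'\in U_w$. Then $u'=a^{-1}u$ lies in $U_{S\setminus\{w\}}\cap U_w=U_S$.
\end{proof}

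\subsection{Examples}\label{ssex}

$\bullet$ Let $n\ge1$. A closed subgroup $G\subset\Aut(X)$ is \emph{$n$-closed} if it contains every automorphism that agrees, on each ball $B(x,n)$, with some element of $G$. Let $U_v\subset G$ be the pointwise stabilizer of $B(v,n)$. Property (L1) is clear.

To check (L2), take $u\in U_v$. Let $a$ be the automorphism equal to $u$ on $X_e$ and to the identity elsewhere. If $x\notin X_e$, then $B(x,n)\cap X_e\subset B(v,n)$, so $a$ is the identity on $B(x,n)$. If $x\in X_e$, then $B(x,n)\setminus X_e\subset B(v,n)$, so $a$ agrees with $u$ on $B(x,n)$. Therefore $a\in G$, and in fact $a\in A_e$ and $a^{-1}u\in U_w$.

\medskip
$\bullet$ Let $X$ be $d$-regular. Colour its edges by $\{1,\dots,d\}$ so that all colours occur at each vertex. An automorphism then induces a permutation of the colours at every vertex. The group $U(F)$ consists of the automorphisms for which all these permutations lie in $F$. It is $1$-closed, and $U(\mathfrak S_d)=\Aut(X)$. We always give it the level structure with $n=1$.

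\medskip
$\bullet$ A \emph{tree of planes} over $\F_q$ is a $(q+1)$-regular tree with the following data:
\begin{itemize}
\item[--] for each vertex $v$, a two-dimensional $\F_q$-vector space $\Lambda_v$;
\item[--] for each vertex $v$, a bijection $w\mapsto\ell_{vw}$ from its neighbours to the lines of $\Lambda_v$;
\item[--] for each oriented edge $(v,w)$, an isomorphism $\theta_{vw}:\ell_{vw}\to\Lambda_w/\ell_{wv}$.
\end{itemize}

Suppose that an isomorphism $g$ between two trees of planes has been defined on a subtree, and let $w$ be a vertex outside this subtree, adjacent to a vertex $v$ in it. The line $g(\ell_{vw})$ determines the vertex $gw$. The maps $\theta_{vw}$ and $\theta_{wv}$ prescribe $g$ on $\Lambda_w/\ell_{wv}$ and on $\ell_{wv}$. There is no other condition, so
\begin{equation}\label{eqext}
g\text{ extends to }\Lambda_w\text{ in exactly }q\text{ ways.}
\end{equation}
In particular, all trees of planes over $\F_q$ are isomorphic. We let $\hat G_q$ be the automorphism group of one of them, with the topology of pointwise convergence on $\bigsqcup_v\Lambda_v$.

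Let $U_v$ be the subgroup that fixes $v$ and acts trivially on $\Lambda_v$. Property (L1) is clear. By \eqref{eqext}, the group $U_v$ is pro-$p$, and the stabilizer of $v$ surjects onto $\GL(\Lambda_v)$. Moreover, the image of $U_v$ in $\GL(\Lambda_w)$ is the unipotent radical of the stabilizer of $\ell_{wv}$.

For $u\in U_v$, the identity outside $X_e$ is compatible with the restriction of $u$ to $\Lambda_w$. By \eqref{eqext}, these two maps extend to an element $a\in A_e$, and $a^{-1}u\in U_w$. This proves (L2).

\begin{rem}
The group $\hat G_q$ is not linear over any field. Each $A_e$ is non-abelian, since it permutes non-trivially the non-trivial subgroups $A_{e'}$ attached to the $q$ edges following $e$. Disjoint half-trees give commuting subgroups. Thus $\hat G_q$ has an infinite strictly descending chain of centralizers, which cannot happen in a linear group. Note also that $\hat G_2$ is the full automorphism group of the trivalent tree.
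\end{rem}

\section{Diagrams and smooth representations}\label{secdiag}

In this section $G$ has an independent level structure $(U_v)_v$.

\subsection{Definition and homology of diagrams}

\begin{defi}
A \emph{diagram} $D$ consists of the following data:
\begin{itemize}
\item[--] vector spaces $D_v$, for $v\in X$, with an action of $G$ on $\bigoplus_vD_v$ such that $gD_v=D_{gv}$ and $U_v$ acts trivially on $D_v$;
\item[--] for each oriented edge $(v,w)$, an isomorphism $\iota_{vw}:D_v^{U_w}\to D_w^{U_v}$, such that $\iota_{wv}=\iota_{vw}^{-1}$ and $g\,\iota_{vw}=\iota_{gv,gw}\,g$.
\end{itemize}
A \emph{subdiagram} is a $G$-stable family of subspaces $D'_v\subset D_v$ such that $\iota_{vw}$ maps $(D'_v)^{U_w}$ into $D'_w$ for all $(v,w)$. A non-zero diagram is \emph{simple} if it has no non-zero proper subdiagram.
\end{defi}

A smooth representation $\pi$ defines a diagram $D(\pi)$, with $D(\pi)_v=\pi^{U_v}$ and with identity maps $\iota_{vw}$. In the other direction, put
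\[
H_0(D)=\Big(\bigoplus_vD_v\Big)\Big/\big\langle\, x-\iota_{vw}x\ :\ (v,w)\text{ an edge},\ x\in D_v^{U_w}\big\rangle .
\]
This is a smooth representation. A morphism $H_0(D)\to\pi$ is the same thing as a morphism $D\to D(\pi)$.

Each $D_v$ injects into $H_0(D)$. Indeed, a non-zero relation is a sum of non-zero terms $x-\iota_{vw}x$, one for each edge of a finite forest. Its component at each leaf of the forest is non-zero, and there are at least two leaves. We therefore regard $D_v$ as a subspace of $H_0(D)$. For a finite subtree $S$, we put $D_S=\sum_{v\in S}D_v$.

The next lemma replaces the averaging operators.

\begin{lem}\label{lemkey}
Let $S$ be a finite subtree with $|S|\geq 2$, let $e=(v,w)$ be terminal for $S$, and let $x\in D_S$. Then $(a-1)x\in D_w$ for every $a\in A_e$. If $x$ is fixed by $A_e$, then $x\in D_{S\setminus\{w\}}$.
\end{lem}

\begin{proof}
Write $x=x'+x_w$ with $x'\in D_{S\setminus\{w\}}$ and $x_w\in D_w$. The group $A_e$ fixes the vector $x'$ and the vertex $w$. Hence $(a-1)x=(a-1)x_w\in D_w$.

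If this vanishes for all $a\in A_e$, then $x_w$ is fixed by $A_e$ and by $U_w$. By (L2) it is fixed by $U_v$. So $x_w=\iota_{wv}x_w$ in $H_0(D)$, and this vector lies in $D_v$.
\end{proof}

\begin{prop}\label{propH}
Let $D$ be a diagram and $\pi$ a smooth representation.
\begin{enumerate}
\item For every finite subtree $R$, we have $H_0(D)^{U_R}=D_R$.
\item Every non-zero subrepresentation of $H_0(D)$ meets some $D_v$ non-trivially.
\item The natural map $H_0(D(\pi))\to\pi$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
For the first point, it is clear that $U_R$ fixes $D_R$. Let $x$ be fixed by $U_R$, and let $S\supset R$ be a minimal finite subtree such that $x\in D_S$. Suppose that $S\ne R$. Lemma \ref{lemleaf} gives an edge $e=(v,w)$, terminal for $S$, with $R\cap X_e=\emptyset$. Then $A_e\subset U_R$ fixes $x$, and Lemma \ref{lemkey} gives $x\in D_{S\setminus\{w\}}$. This contradicts the minimality of $S$.

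For the second point, take a non-zero vector $x$ of the subrepresentation and a minimal finite subtree $S$ with $x\in D_S$. If $|S|=1$, we are done. Otherwise, let $e=(v,w)$ be terminal for $S$. By minimality and Lemma \ref{lemkey}, there is $a\in A_e$ such that $(a-1)x$ is a non-zero vector of $D_w$.

The kernel of the map in the third point meets every $D(\pi)_v$ trivially. It is zero by the second point.
\end{proof}

\begin{cor}\label{corequiv}
The functors $H_0$ and $D(\cdot)$ are inverse equivalences between diagrams and smooth representations $\pi$ with $\pi=\sum_v\pi^{U_v}$. The representation $H_0(D)$ is irreducible if and only if $D$ is simple. It is admissible if and only if all the $D_v$ are finite-dimensional.
\end{cor}

\begin{proof}
The equivalence follows from the first point of Proposition \ref{propH}, applied to $R=\{v\}$, and from the third point. The admissibility criterion follows from the first point, since the $U_R$ form a basis of neighbourhoods of $1$.

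Let $\pi'\subset H_0(D)$ be a non-zero subrepresentation. The spaces $\pi'\cap D_v$ form a subdiagram, which is non-zero by the second point. If $D$ is simple, then $\pi'$ contains every $D_v$, so $\pi'=H_0(D)$.

Conversely, let $D'$ be a non-zero proper subdiagram. The map $H_0(D')\to H_0(D)$ is injective by the second point. Its image has $U_v$-invariants $D'_v$, so it is a non-zero proper subrepresentation.
\end{proof}

\subsection{Cuspidal representations}

\begin{defi}\label{defcusp}
A \emph{cuspidal pair} $(S,\sigma)$ consists of a finite subtree $S$ and an irreducible representation $\sigma$ of $G_S/U_S$ such that
\begin{equation}\label{eqcusp}
\sigma^{A_e}=0\quad\text{for every edge $e$ terminal for $S$.}
\end{equation}
The representation $\cind_{G_S}^G\sigma$ is then called \emph{cuspidal}.
\end{defi}

Let $\sigma$ be any representation of $G_S/U_S$ that satisfies \eqref{eqcusp}. We write
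\[
\cind_{G_S}^G\sigma=\bigoplus_{S'\in G\cdot S}\sigma_{S'},\qquad\sigma_{gS}=g\otimes\sigma .
\]
Each summand $\sigma_{S'}$ is fixed by $U_{S'}$ and satisfies \eqref{eqcusp} relative to $S'$.

\begin{lem}\label{lemcusp}
With this notation, the following statements hold.
\begin{enumerate}
\item Every non-zero subrepresentation of $\cind_{G_S}^G\sigma$ meets $\sigma_S$ non-trivially.
\item For every finite subtree $R$, we have $(\cind_{G_S}^G\sigma)^{U_R}=\bigoplus_{S'\subset R}\sigma_{S'}$.
\end{enumerate}
\end{lem}

\begin{proof}
In the subrepresentation, choose a non-zero vector $x=x_1+\dots+x_m$ with as few components as possible. Here $0\ne x_i\in\sigma_{S_i}$ and the $S_i$ are distinct.

Suppose that $m\ge2$. The $S_i$ have the same cardinality, so their union is not contained in $S_1$. Lemma \ref{lemleaf} gives an edge $e=(v,w)$, terminal for $\bigcup_iS_i$, with $S_1\cap X_e=\emptyset$. The group $A_e$ preserves every $\sigma_{S_i}$, and it fixes $x_1$ because $A_e\subset U_{S_1}$. The edge $e$ is terminal for some $S_j$, so by \eqref{eqcusp} there is $a\in A_e$ that moves $x_j$. Then $(a-1)x$ is non-zero and has fewer components than $x$. This contradiction shows that $m=1$, and a translate of $x$ lies in $\sigma_S$.

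For the second point, the right side is clearly fixed by $U_R$. Let $x$ be fixed by $U_R$ and let $S'\not\subset R$. Choose $e$ terminal for $S'$ with $R\cap X_e=\emptyset$. The group $A_e$ lies in $U_R$ and stabilizes $S'$. Hence it fixes the component of $x$ in $\sigma_{S'}$, which is zero by \eqref{eqcusp}.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\pi$ be irreducible and smooth. If some $\pi^{U_v}$ is non-zero, then $\pi=\sum_v\pi^{U_v}$. Corollary \ref{corequiv} deals with these representations and gives all the assertions about the first kind.

Suppose that all the $\pi^{U_v}$ vanish. Choose a finite subtree $S$ of minimal cardinality such that $\sigma=\pi^{U_S}$ is non-zero. Then $|S|\ge2$. If $e=(v,w)$ is terminal for $S$, Lemma \ref{lemfact} gives
\[
\sigma^{A_e}=\pi^{U_{S\setminus\{w\}}}=0 .
\]
The natural map $\cind_{G_S}^G\sigma\to\pi$ is surjective because $\pi$ is irreducible. It is injective on $\sigma_S$, hence injective by Lemma \ref{lemcusp}. A non-zero proper subrepresentation of $\sigma$ would induce one of $\pi$. So $\sigma$ is irreducible, and $(S,\sigma)$ is a cuspidal pair.

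Conversely, let $(S,\sigma)$ be a cuspidal pair. The first point of Lemma \ref{lemcusp} shows that $\cind_{G_S}^G\sigma$ is irreducible. Since $G_S/U_S$ is finite, $\sigma$ is finite-dimensional, and the second point gives admissibility.

The second point also shows that the minimal subtrees $R$ with non-zero $U_R$-invariants are the translates of $S$, and that the $U_S$-invariants are $\sigma$. This gives the uniqueness of the pair. It also shows that the representation is not of the first kind when $|S|\ge2$.
\end{proof}

\subsection{The case of a single orbit of edges}\label{sstrans}

Suppose that $G$ is transitive on oriented edges. Fix an edge $(v_0,v_1)$, and suppose that an element $\mathsf s\in G$ with $\mathsf s^2=1$ exchanges its ends. Put $F=G_{v_0}/U_{v_0}$, and let $H$ be the image of $U_{v_1}$ in $F$.

A diagram $D$ gives a $kF$-module $V=D_{v_0}$ and an involution $s=\mathsf s\circ\iota_{v_0v_1}$ of $V^H$. They satisfy
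\begin{equation}\label{eqcomp}
s(gx)=(\mathsf sg\mathsf s)\,s(x)\qquad(g\in G_{v_0}\cap G_{v_1},\ x\in V^H).
\end{equation}
Conversely, a pair $(V,s)$ satisfying \eqref{eqcomp} defines a diagram by
\[
\bigoplus_vD_v=\cind_{G_{v_0}}^GV,\qquad \iota_{gv_0,gv_1}(g\otimes x)=g\mathsf s\otimes s(x).
\]
Condition \eqref{eqcomp} makes the second formula independent of the choice of $g$. These constructions are inverse to each other, so we identify diagrams with pairs $(V,s)$. The subdiagrams are the submodules $V'\subset V$ such that $s$ preserves $(V')^H$.

\section{Study of the Burger--Mozes groups}

From now on $k$ is algebraically closed. Let $F\subset\mathfrak S_d$ be transitive, with $d\ge3$, and let $G=U(F)$. We take for $(v_0,v_1)$ an edge of colour $1$, and for $\mathsf s$ the colour-preserving automorphism that inverts it.

For each $f\in F$ there is an automorphism that fixes $v_0$ and induces $f$ at every vertex. If $f(1)=1$, we may replace it by the identity on the side of $v_1$. It follows that \S\ref{sstrans} applies, that $G_{v_0}/U_{v_0}$ is the given group $F$, and that $H$ is the stabilizer of $1$. The group $G_{v_0}\cap G_{v_1}$ acts trivially on $V^H$, so \eqref{eqcomp} is automatic. A diagram is thus a $kF$-module $V$ with an arbitrary involution $s$ of $V^H$.

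Let $P=k[F/H]$, with basis $e_1,\dots,e_d$. Put $\mathbf 1=\sum_ie_i$, and let $P_0\subset P$ be the submodule of vectors whose coordinates have sum zero.

\subsection{The Hecke algebra}

For a $kF$-module $V$, consider the trace
\[
t:V^H\to V^F\subset V^H,\qquad t(x)=\sum_{g\in F/H}gx .
\]
It satisfies $t^2=dt$. Thus $V^H$ is a module over $\EC=k[t]/(t^2-dt)$. If $(V,s)$ is a diagram, then $V^H$ is a module over
\[
\HC=k\langle s,t\rangle/(s^2-1,\ t^2-dt).
\]
This is the Iwahori--Hecke algebra of $\PGL_2$ with parameter $d-1$. Its simple modules are well known. We include the argument to make clear that it works in every characteristic.

\begin{lem}\label{lemhecke}
The simple $\HC$-modules are the following.
\begin{enumerate}
\item The one-dimensional modules, on which $s=\pm1$ and $t\in\{0,d\}$.
\item The pairwise non-isomorphic modules $M_a$, for $a\ne\pm d$. Here $M_a$ has basis $(m,sm)$, with $tm=dm$ and $t(sm)=am$.
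\end{enumerate}
In the second case, $m\in tM_a$, and $M_a$ is free of rank one over $\EC$.
\end{lem}

\begin{proof}
Put $z=st+ts-ds$. We have $sz=zs=t+sts-d$ and $tz=zt=tst$, so $z$ is central. The algebra $\HC$ is spanned over $k[z]$ by $1,s,t,st$.

Let $M$ be simple. It is finitely generated over $k[z]$, and each polynomial in $z$ acts on it either as zero or bijectively. As $k(z)$ is not a finite $k[z]$-module, $z$ acts by a scalar $a$. So $M$ is a simple module over an algebra of dimension at most $4$, and $\dim M\le2$.

Suppose that $\dim M=2$. Then $t$ is not a scalar, since otherwise an eigenline of $s$ would be a submodule. Hence $M$ is free of rank one over $\EC$. For $0\ne m\in tM$ we have $tm=dm$ and $t(sm)=zm=am$. Thus $M\cong M_a$.

Conversely, the formulas define a module $M_a$ for every $a\in k$, on which $z$ acts by $a$. An $s$-stable line is spanned by $m\pm sm$, and $t(m\pm sm)=(d\pm a)m$. So $M_a$ is simple exactly when $a\ne\pm d$.
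\end{proof}

\subsection{Admissibility}

\begin{lem}\label{lemexact}
Suppose that $r_k(F)=2$. Then $P^H$ is free over $\EC$ with basis $e_1$, and the functor $V\mapsto V^H$ is exact on subquotients of the modules $P^n$. Moreover, if $V$ is any $kF$-module and $M\subset V^H$ is stable under $t$, then $(kF\cdot M)^H=M$.
\end{lem}

\begin{proof}
For a finite-dimensional module $V$, let $r(V)$ be the sum of $\dim L^H$ over its composition factors $L$. An exact sequence $0\to V'\to V\to V''\to0$ gives
\[
\dim V^H\le\dim (V')^H+\dim (V'')^H\le r(V')+r(V'')=r(V).
\]
The vectors $e_1$ and $te_1=\mathbf 1$ of $P^H$ are independent, and $r(P)=2$. So they form a basis of $P^H$, and the equality $\dim V^H=r(V)$ holds for $V=P^n$. By the displayed inequalities, this equality passes to submodules and quotients, and it forces the sequences of invariants to be exact.

For the last assertion, we may assume that $M$ is finite-dimensional. A basis of $M$ gives a surjection $P^n\to kF\cdot M$. It remains surjective on invariants, and the image of $(P^H)^n$ is $M+tM=M$.
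\end{proof}

\begin{prop}\label{propsimple}
Suppose that $r_k(F)=2$. Then $(V,s)\mapsto V^H$ is a bijection from the isomorphism classes of simple diagrams with $V^H\ne0$ to those of simple $\HC$-modules. These diagrams are finite-dimensional.
\end{prop}

\begin{proof}
Let $(V,s)$ be simple and let $M\subset V^H$ be a non-zero $\HC$-submodule. By Lemma \ref{lemexact}, $kF\cdot M$ is a subdiagram with invariants $M$. Therefore $V=kF\cdot M$ and $V^H=M$. So $V^H$ is simple and generates $V$, and $V$ is finite-dimensional by Lemma \ref{lemhecke}.

Conversely, let $M$ be a simple $\HC$-module. Let $\EC$ act on $P$ by $te_i=\mathbf 1$, and put $\tilde V=P\otimes_{\EC}M$. A finite presentation of $M$ over $\EC$, together with Lemma \ref{lemexact}, shows that $\tilde V^H=M$.

Let $L$ be the sum of all submodules of $\tilde V$ that have no non-zero $H$-invariant. By exactness, $L^H=0$. For the same reason, $V(M)=\tilde V/L$ has invariants $M$, and each of its non-zero submodules has a non-zero invariant. Since $M$ is simple and generates $V(M)$, the diagram $(V(M),s)$ is simple.

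Finally, let $(V,s)$ be any simple diagram with $V^H=M$. The map $\tilde V\to V$ given by $ge_1\otimes x\mapsto gx$ is surjective, and it is bijective on invariants. Its kernel therefore lies in $L$. The image of $L$ has no non-zero invariant, by exactness. It is thus a proper subdiagram, hence zero. We conclude that $V\cong V(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}, first part]
We apply Theorem \ref{thmB}. A simple diagram with $V^H=0$ is a simple $kF$-module without non-zero $H$-invariants, and then $H_0(V,s)=\cind_{G_{v_0}}^GV$. By (L2), the group $A_{(v_1,v_0)}$ has image $H$ in $F$. So these diagrams give exactly the cuspidal representations with $|S|=1$. The other simple diagrams are described by Proposition \ref{propsimple}. All of them are finite-dimensional, so all irreducible smooth representations are admissible.
\end{proof}

\subsection{The full automorphism group and proof of Theorem \ref{thmA}}

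Let $F=\mathfrak S_d$.

\begin{lem}\label{lemsym}
We have $r_k(\mathfrak S_d)=2$ in every characteristic. Every non-zero submodule of $P$ has a non-zero $H$-invariant.
\end{lem}

\begin{proof}
A submodule that is not contained in $k\mathbf 1$ contains some $e_i-e_j$, as one sees by applying $(i\,j)-1$. It therefore contains $P_0$. So the submodules of $P$ are $0$, $k\mathbf 1$, $P_0$ and $P$. The non-zero invariant vectors $\mathbf 1$ and $de_1-\mathbf 1\in P_0$ give the second assertion.

If $d\ne0$ in $k$, then $P=k\mathbf 1\oplus P_0$ is semisimple, and $r_k(F)=\dim P^H=2$.

If $d=0$ in $k$, the composition factors are $k$, $P_0/k\mathbf 1$ and $k$. Let $x\in P_0$ be $H$-invariant modulo $k\mathbf 1$. For $h\in H$, the first coordinate of $hx-x$ is zero, so $hx=x$. Thus $x=\alpha e_1+\beta\mathbf 1$, and the condition $x\in P_0$ gives $\alpha=0$. The middle factor therefore has no non-zero invariant, and again $r_k(F)=2$.
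\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{lemsym} and the first part of Theorem \ref{thmC}, it remains to identify the representations attached to the modules of Lemma \ref{lemhecke}.

The modules with $t=d$ and $s=\pm1$ give the characters $1$ and $\varepsilon$. If $d=0$ in $k$, there are no other one-dimensional modules.

Suppose that $d\ne0$ in $k$. Consider the indicator functions of the ends of the $d$ half-trees issuing from $v_0$. They generate $\St$, and they span a copy of $P/k\mathbf 1\cong P_0$ in it. On the $H$-invariant line of this module we have $t=0$ and $s=-1$. We obtain a surjection $H_0(P_0,-1)\to\St$. Its source is irreducible, so it is an isomorphism. Twisting by $\varepsilon$ changes the sign of $s$.

Now let $a\ne\pm d$. Since $M_a$ is free of rank one over $\EC$, Lemma \ref{lemsym} gives $V(M_a)\cong P$. Put $\pi=H_0(V(M_a),s)$. The vector $m\in tM_a$ is fixed by $G_{v_0}$, and $t(sm)=am$. So there is a morphism $\pi_a\to\pi$ that sends the classes of $v_0$ and $v_1$ to $m$ and $sm$.

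Let $V\subset\pi_a$ be the span of the classes of $v_0$ and its neighbours. These $d+1$ classes satisfy a non-trivial relation, so $\dim V\le d$. The space $V$ maps onto $V(M_a)$, which has dimension $d$. Hence it maps bijectively, and $V^H$ is spanned by the classes of $v_0$ and $v_1$. The inverse map is then a morphism of diagrams $(V(M_a),s)\to D(\pi_a)$. It induces a non-zero surjection $\pi\to\pi_a$, which is an isomorphism because $\pi$ is irreducible.
\end{proof}

\begin{rem}
If $p\mid d-1$, then $\pi_0$ is of supersingular nature: it has no non-zero linear form that is constant on the horocycles centred at a given end. Such a form would be a function $f$ on $\Z$ with $f(n-1)+(d-1)f(n+1)=0$ for all $n$, which forces $f=0$.
\end{rem}

\subsection{Non-admissible representations}

We now prove the second part of Theorem \ref{thmC}. Suppose that $d\ne0$ in $k$ and that $r_k(F)>2$. Call a $kF$-module \emph{good} if each of its non-zero submodules has a non-zero $H$-invariant. It suffices to test this on simple submodules, so direct sums of good modules are good.

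The operator $t/d$ is a projector. For every module $V$, it gives a functorial decomposition
\[
V^H=V^F\oplus V^\circ,\qquad V^\circ=\ker t .
\]
We have $P=k\mathbf 1\oplus P_0$. The module $P_0$ is generated by a vector of $P_0^\circ$ and has no trivial quotient.

\begin{lem}\label{lemY}
There is a good quotient $Y$ of $P_0$ with $\dim Y^H\ge2$ and $\dim Y^F\le1$.
\end{lem}

\begin{proof}
Every simple quotient of $P_0$ is non-trivial and has a non-zero $H$-invariant. If the $H$-invariants of the head of $P_0$ have dimension at least two, take the head for $Y$.

Otherwise, since $r_k(F)>2$, the radical of $P_0$ has a composition factor $L_1/L_0$ with a non-zero $H$-invariant. Choose a submodule $L\subset P_0$ that is maximal subject to $L\cap L_1=L_0$, and put $Y=P_0/L$. The socle of $Y$ is $L_1/L_0$, so $Y$ is good and $\dim Y^F\le1$. This socle lies in the radical of $Y$. An invariant generator of $Y$ and a non-zero invariant of the socle are therefore independent.
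\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}, second part]
By Corollary \ref{corequiv}, it suffices to construct an infinite-dimensional simple diagram.

Take $Y$ as in Lemma \ref{lemY}. The vectors of $Y^\circ$ that generate $Y$ form a non-empty Zariski open set, so $Y^\circ$ has a basis $y_1,\dots,y_c$ consisting of generators. Let $W$ be a vector space with basis $(w_n)_{n\in\Z}$ and trivial action of $F$. Put
\[
Z=Y^\circ\otimes W,\qquad u_n=y_1\otimes(w_{n-1}+w_{n+1})\in Z .
\]
The vectors $u_n$ are linearly independent. We define a good module $V=V_1\oplus(Y\otimes W)$, with trivial action on $V_1$, an isomorphism $j:V^F\to Z$, and a basis $(b_{i,n})$ of $Z$. There are two cases.
\begin{enumerate}
\item[(a)] Suppose that $Y^F=ky_0\ne0$. Let $V_1$ be a complement in $Z$ of the span of the $u_n$. Let $j$ be the inclusion on $V_1$, and put $j(y_0\otimes w_n)=u_n$. Put $b_{i,n}=y_i\otimes w_n$.
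\item[(b)] Suppose that $Y^F=0$, so that $c\ge2$. Let $V_1$ be a copy of $Z$, and let $j$ be the identity. Put $b_{i,n}=y_i\otimes w_n$ for $i\ne2$, and $b_{2,n}=y_2\otimes w_n+u_n$.
\end{enumerate}

Let $\tau$ be an endomorphism of $Z$ that is diagonal in the basis $(b_{i,n})$, with pairwise distinct eigenvalues different from $\pm1$. Using $j$, identify $V^H=V^F\oplus V^\circ$ with $Z\oplus Z$, and put
\[
s=\begin{pmatrix}\tau&1-\tau^2\\1&-\tau\end{pmatrix}.
\]
Then $s^2=1$. We claim that the diagram $(V,s)$ is simple.

Let $V'$ be a non-zero subdiagram. Since $V$ is good, $(V')^H\ne0$. Stability under $t$ gives $(V')^H=Z_1\oplus Z_2$ with $Z_1,Z_2\subset Z$. Stability under $s$ then gives
\[
\tau Z_1\subset Z_1,\qquad\tau Z_2\subset Z_2,\qquad(1-\tau^2)Z_2\subset Z_1\subset Z_2 .
\]
By the choice of $\tau$, the spaces $Z_1$ and $Z_2$ are equal to one space $Z'$, spanned by a non-empty subset of the basis $(b_{i,n})$.

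We first show that $V'$ contains some $Y\otimes w_n$. This is clear if $Z'$ contains a vector $y_i\otimes w_n$, because $y_i$ generates $Y$. The only other possibility is that we are in case (b) and that $Z'$ is spanned by vectors $b_{2,l}$.

In that situation, fix $b_{2,n}\in Z'$ and let $Y'$ be the module that it generates. It lies in $Y\otimes\langle w_{n-1},w_n,w_{n+1}\rangle$. Consider a combination of the $b_{2,l}$ lying in this space. Looking at its largest and smallest indices, we see that it is a multiple of $b_{2,n}$. Since $(Y')^H\subset Z'$, the space $(Y')^H$ is a line. The module $Y'$ is good and generated by this line, so it is simple. Taking the coefficient of $w_n$ maps $Y'$ onto $Y$. Thus $Y'\cong Y$, which contradicts $\dim Y^H\ge2$.

Now suppose that $Y\otimes w_n\subset V'$. In case (a) we get
\[
j(y_0\otimes w_n)=b_{1,n-1}+b_{1,n+1}\in Z',
\]
and in case (b) we get
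\[
y_2\otimes w_n=b_{2,n}-b_{1,n-1}-b_{1,n+1}\in Z'.
\]
In both cases $b_{1,n\pm1}\in Z'$, so $Y\otimes w_{n\pm1}\subset V'$. By induction, $V'$ contains $Y\otimes W$. Then $Z'=Z$, and $V'=V$.
\end{proof}

\section{Mod $p$ representations of the group $\hat G_q$}

In this section $k=\bar\F_p$ and $q$ is a power of $p$.

\subsection{Relation with $\GL_2(K)$}

Let $K$ be a local field with ring of integers $\OC$, residue field $\F_q$ and uniformizer $\varpi$. Its Bruhat--Tits tree is a tree of planes in the following way. For a vertex $v=[L]$, put $\Lambda_v=L/\varpi L$, where the different choices of $L$ are identified by powers of $\varpi$. For a neighbour $w=[L']$ with $\varpi L\subset L'\subset L$, put $\ell_{vw}=L'/\varpi L$. Then $\Lambda_w/\ell_{wv}$ is also $L'/\varpi L$, and we take the identity for $\theta_{vw}$.

We obtain a continuous homomorphism
\[
G_K:=\GL_2(K)/\varpi^{\Z}\longrightarrow\hat G_q .
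\]
Put $\Pi=\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right)$, $v_0=[\OC^2]$ and $v_1=\Pi v_0$. The image $\mathsf s$ of $\Pi$ exchanges $v_0$ and $v_1$, and $\mathsf s^2=1$. So \S\ref{sstrans} applies, with $F=\GL_2(\F_q)$ and with $H$ the group of upper triangular unipotent matrices.

The common stabilizer of $v_0$ and $v_1$ acts on $V^H$ through $\GL(\ell_{v_0v_1})\times\GL(\ell_{v_1v_0})$, and $\mathsf s$ exchanges the two factors. A diagram for $\hat G_q$ is therefore a representation $V$ of $\GL_2(\F_q)$ with an involution $s$ of $V^H$ such that
\[
s\circ\begin{pmatrix}\alpha&0\\0&\beta\end{pmatrix}=\begin{pmatrix}\beta&0\\0&\alpha\end{pmatrix}\circ s\qquad(\alpha,\beta\in\F_q^\times).
\]
Since $G_K$ is already transitive on oriented edges, we have
\begin{equation}\label{eqres}
H_0(V,s)|_{G_K}=\big(\cind_{\GL_2(\OC)}^{G_K}V\big)\big/\big\langle\, g\otimes x-g\Pi\otimes s(x)\ :\ g\in G_K,\ x\in V^H\big\rangle .
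\end{equation}

\subsection{Irreducible representations and proof of Theorem \ref{thmD}}

The group $U_v$ is pro-$p$, so every non-zero smooth representation of $\hat G_q$ has non-zero $U_v$-invariants. The first part of Theorem \ref{thmD} follows from Corollary \ref{corequiv}.

For the second part, take $K=\Q_p$ and $\varpi=p$, and write $G=G_{\Q_p}$. Let $I_1$ be the pro-$p$ Iwahori subgroup, that is, the preimage of $H$ in $\GL_2(\Z_p)$. We use the following result.

\begin{thm}[\cite{Oll}]\label{thmOll}
The functor $\pi\mapsto\pi^{I_1}$ is an equivalence from the category of smooth $\bar\F_p$-representations of $G$ generated by their $I_1$-invariants to the category of modules over the Hecke algebra of $(G,I_1)$.
\end{thm}

Let $\mathcal C$ be the category of diagrams $(V,s)$ such that $V^H$ generates $V$.

\begin{lem}\label{leminv}
For $(V,s)$ in $\mathcal C$, we have $H_0(V,s)^{I_1}=V^H$.
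\end{lem}

\begin{proof}
Put $\pi=H_0(V,s)|_G$. The Hecke algebra of $(G,I_1)$ is generated by the double coset of $\Pi$ and the double cosets contained in $\GL_2(\Z_p)$. So $V^H$ is a Hecke submodule of $\pi^{I_1}$. It generates $\pi$ by \eqref{eqres}.

By Theorem \ref{thmOll}, the inclusion $V^H\subset\pi^{I_1}$ comes from a morphism $\pi'\to\pi$ with $(\pi')^{I_1}=V^H$. The kernel of this morphism has no non-zero $I_1$-invariant, so it is zero. Its image contains $V^H$, so it is all of $\pi$. Hence $\pi^{I_1}=V^H$.
\end{proof}

Put $\hat I_1=U_{v_0}U_{v_1}$. This is an open pro-$p$ subgroup of $\hat G_p$.

\begin{thm}\label{thmres}
Restriction is an equivalence from the smooth representations of $\hat G_p$ generated by their $\hat I_1$-invariants to the smooth representations of $G$ generated by their $I_1$-invariants.
\end{thm}

\begin{proof}
We show that $H_0$ identifies $\mathcal C$ with each of the two categories.

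Let $\hat\pi$ lie in the first category, and put $V=kF\cdot\hat\pi^{\hat I_1}\subset\hat\pi^{U_{v_0}}$. Then $V^H=\hat\pi^{\hat I_1}$, so $V$ is a subdiagram of $D(\hat\pi)$, and it belongs to $\mathcal C$. The map $H_0(V,s)\to\hat\pi$ is surjective by hypothesis, and injective by the second point of Proposition \ref{propH}. Conversely, for $(V,s)$ in $\mathcal C$, the representation $H_0(V,s)$ is generated by its $\hat I_1$-invariants. Corollary \ref{corequiv} now gives the first identification.

Let $\pi$ lie in the second category, and let $V(\pi)$ be the $\GL_2(\Z_p)$-subrepresentation generated by $\pi^{I_1}$. It is a $kF$-module with $V(\pi)^H=\pi^{I_1}$. With $s=\Pi$, it is an object of $\mathcal C$. By \eqref{eqres} there is a natural surjection
\[
H_0(V(\pi),s)|_G\longrightarrow\pi .
\]
It is bijective on $I_1$-invariants by Lemma \ref{leminv}, so it is injective. The same lemma shows that $V(H_0(V,s)|_G)=V$ for every $(V,s)$ in $\mathcal C$. This gives the second identification.
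\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmD}]
The groups $I_1$ and $\hat I_1$ are pro-$p$. Hence, on either side, every non-zero smooth representation contains a non-zero subrepresentation that belongs to the category of Theorem \ref{thmres}. In particular, the irreducible representations belong to these categories.

The two functors of Theorem \ref{thmres} do not change the underlying vector spaces, so they preserve inclusions. It follows that an object is irreducible for $\hat G_p$ if and only if it is irreducible for $G$. This gives the bijection.

Finally, an irreducible smooth representation of $G$ has a central character, because the centre of $G$ acts on it through $\F_p^\times$. It is therefore admissible by the classification of \cite{BL,Bre}. Its extension to $\hat G_p$ is then admissible too.
\end{proof}

\begin{thebibliography}{BEW15}

\bibitem[Ama03]{Ama} O.~Amann. \emph{Groups of tree-automorphisms and their unitary representations}. PhD thesis, ETH Z\"urich, 2003.

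\bibitem[BEW15]{BEW} C.~Banks, M.~Elder and G.~A.~Willis. Simple groups of automorphisms of trees determined by their actions on finite subtrees. \emph{J. Group Theory} 18 (2015).

\bibitem[BL94]{BL} L.~Barthel and R.~Livn\'e. Irreducible modular representations of $\GL_2$ of a local field. \emph{Duke Math. J.} 75 (1994).

\bibitem[BM00]{BM} M.~Burger and S.~Mozes. Groups acting on trees: from local to global structure. \emph{Publ. Math. IH\'ES} 92 (2000).

\bibitem[BP12]{BP} C.~Breuil and V.~Pa\v sk\=unas. Towards a modulo $p$ Langlands correspondence for $\GL_2$. \emph{Mem. Amer. Math. Soc.} 216 (2012).

\bibitem[Bre03]{Bre} C.~Breuil. Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$, I. \emph{Compositio Math.} 138 (2003).

\bibitem[Car73]{Car} P.~Cartier. Harmonic analysis on trees. In \emph{Proc. Sympos. Pure Math.} 26, Amer. Math. Soc., 1973.

\bibitem[Cio15]{Cio} C.~Ciobotaru. A note on type I groups acting on $d$-regular trees. Preprint, 2015.

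\bibitem[FTN91]{FTN} A.~Fig\`a-Talamanca and C.~Nebbia. \emph{Harmonic analysis and representation theory for groups acting on homogeneous trees}. London Math. Soc. Lecture Note Ser. 162, Cambridge Univ. Press, 1991.

\bibitem[GLS23]{GLS} E.~Ghate, D.~Le and M.~Sheth. Non-admissible irreducible representations of $p$-adic $\GL_n$ in characteristic $p$. \emph{Represent. Theory} 27 (2023).

\bibitem[HR19]{HR} C.~Houdayer and S.~Raum. Locally compact groups acting on trees, the type I conjecture and non-amenable von Neumann algebras. \emph{Comment. Math. Helv.} 94 (2019).

\bibitem[Oll09]{Oll} R.~Ollivier. Le foncteur des invariants sous l'action du pro-$p$-Iwahori de $\GL_2(F)$. \emph{J. Reine Angew. Math.} 635 (2009).

\bibitem[Ols77]{Ols} G.~I.~Olshanskii. Classification of irreducible representations of groups of automorphisms of Bruhat--Tits trees. \emph{Funct. Anal. Appl.} 11 (1977).

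\bibitem[Pa\v s04]{Pas} V.~Pa\v sk\=unas. Coefficient systems and supersingular representations of $\GL_2(F)$. \emph{M\'em. Soc. Math. Fr.} 99 (2004).

\bibitem[Sch15]{Sch} B.~Schraen. Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\GL_2(F)$. \emph{J. Reine Angew. Math.} 704 (2015).

\bibitem[Sem23]{Sem} L.~Semal. Unitary representations of totally disconnected locally compact groups satisfying Ol'shanskii's factorization. \emph{Represent. Theory} 27 (2023).

\bibitem[SS97]{SS} P.~Schneider and U.~Stuhler. Representation theory and sheaves on the Bruhat--Tits building. \emph{Publ. Math. IH\'ES} 85 (1997).

\bibitem[Tit70]{Tit} J.~Tits. Sur le groupe des automorphismes d'un arbre. In \emph{Essays on topology and related topics}, Springer, 1970.

\bibitem[Wu21]{Wu} Z.~Wu. A note on presentations of supersingular representations of $\GL_2(F)$. \emph{Manuscripta Math.} 165 (2021).

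\end{thebibliography}
\end{document}
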